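\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assum}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Bb}{\mathbb{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\e}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{\textbf{Online vector balancing and mean curvature flow:
Sharp thresholds for arbitrary norms and targets}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the optimal value of online balancing of Gaussian vectors, for any Lipschitz cost, is given by mean curvature flow with constant forcing, up to an error independent of the dimension. This yields a sharp online threshold for every target set. It also determines the online discrepancy to first order, at every horizon, for every norm of large Dvoretzky dimension; Fiedler, Jackson, Lacker \& Niles-Weed \cite{FJLN} recently solved the case of the maximum norm at proportional horizons. As a by-product we compute the extinction time of high-dimensional symmetric convex bodies.
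\end{abstract}

\section{Introduction}

\noindent Assigning signs to a stream of vectors, so that the signed sum ends in a prescribed set, is a basic problem of discrepancy theory. It includes the online versions of the binary perceptron and of matrix discrepancy. When the input consists of $T$ independent standard Gaussian vectors in $\R^n$, the best online algorithm solves a stochastic control problem. The dynamic programming recursion says little about its value when $n$ is large. The usual diffusion approximation is not available either, since one step has length about $\sqrt n$ and may be as long as the target is wide.

\bigskip

For the maximum norm and $T$ proportional to $n$, the optimal discrepancy of random inputs has order $\sqrt n$; see Bansal \& Spencer \cite{BS} and Gamarnik, K{\i}z{\i}lda\u{g}, Perkins \& Xu \cite{GKPX}. The constant was identified for Gaussian inputs in \cite{FJLN}, through a one-dimensional mean field control problem. Jo \& Lee \cite{JL} proved that it is the same for all i.i.d.\ standardized entries with four moments. These analyses follow a typical coordinate, and rely on the target being a product of intervals. For general norms, upper bounds follow from the subgaussian signings of Kulkarni, Reis \& Rothvoss \cite{KRR}. For the operator norm, particular algorithms were analyzed by Kunisky \& Zhang \cite{KZ} and K{\i}z{\i}lda\u{g} \& Li \cite{KL}. To our knowledge, neither the optimal value for a general norm nor the existence of a sharp threshold for a general target was known.

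\bigskip

We answer both questions by replacing the control problem with a deterministic geometric evolution. Let $f$ be $1$-Lipschitz, and let $u(t,\cdot)$ be obtained by moving each sublevel set of $f$ with outward normal velocity $\sqrt{2/\pi}-H/2$, where $H$ is the sum of the principal curvatures. We prove that
\begin{equation}\label{eq:intro}
\Big|\inf_{\e\ {\rm online}}\E f\Big(\sum_{k=1}^T\e_kg_k\Big)-u(T,0)\Big|\le 3\sqrt T
\qquad\mbox{for all } n\mbox{ and }T.
\end{equation}
No convexity, symmetry or product structure is assumed. The forcing can change the value by an amount of order $T$, and the curvature by an amount of order $\sqrt{nT}$, so the error is of lower order than both. If the forcing is perturbed by $\pm\delta$, the error becomes $O(1/\delta)$, uniformly in $T$ and with exponential tails. This second form gives the sharp thresholds.

\bigskip

The proof combines ideas from two areas. That a sign acts as a drift of length at most $\sqrt{2/\pi}$ on a Gaussian walk is the starting point of \cite{FJLN}. We make this quantitative with F\"ollmer's drift \cite{F}, used as in Lehec's proof \cite{L} of Talagrand's inequality \cite{Ta}. On the other side, Buckdahn, Cardaliaguet \& Quincampoix \cite{BCQ} and Soner \& Touzi \cite{ST} represented mean curvature flow by a Brownian motion deprived of one direction. Restoring that direction adds a variance of one per unit time in any dimension, and we exploit this by doubling the variables, as in the continuous dependence estimates of \cite{JK}. Mean curvature flow also arises from \emph{adversarial} balancing games in Kohn \& Serfaty \cite{KS} and Guillen \& Kobzar \cite{GK}. Those are limits of small steps in a fixed dimension, whereas our steps are random and large.

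\bigskip

Section \ref{sec:2} proves the comparison and deduces the thresholds for target sets and norms. Section \ref{sec:3} treats algorithms that see the vectors in batches, and non-Gaussian vectors, whose coordinates may be dependent. Section \ref{sec:4} discusses three norms and applies the comparison to the unforced flow.

\section{Comparison result for Gaussian vectors}\label{sec:2}

\subsection{Notations}

We write $|\cdot|$ for the Euclidean norm of $\R^n$, $\Bb$ for its closed unit ball, $g$ for a standard Gaussian vector, and $B$ for a Brownian motion in $\R^n$ with filtration $(\mathcal F_t)$. Lipschitz constants refer to $|\cdot|$. The letters $C,c$ stand for positive absolute constants whose values may vary.

Let $Z\subset\R^n$ be nonempty, compact and convex, and let $f$ be Lipschitz. We denote by $u^Z[f]$ the viscosity solution of the level set equation
\begin{equation}\label{eq:mcf}
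\partial_tu=\frac12\Big(\Delta u-\frac{D^2u\,Du\cdot Du}{|Du|^2}\Big)+\min_{b\in Z}b\cdot Du,
\qquad u(0,\cdot)=f.
\end{equation}
In particular, if a $C^{1,2}$ function $\chi$ touches $u$ from above at a point with $t>0$, then at this point
\begin{equation}\label{eq:visc}
\partial_t\chi\le\frac12\big(\Delta\chi-D^2\chi\,e\cdot e\big)+\min_{b\in Z}b\cdot D\chi
\quad\mbox{for some unit vector }e,
\end{equation}
whether or not $D\chi=0$. The opposite inequality holds, for some $e$, if $\chi$ touches from below. We use the following classical facts \cite{CGG,ES,GGIS,BSS}.
\begin{itemize}
\item There is a unique solution that is uniformly continuous on each $[0,T]\times\R^n$, and it is nondecreasing in $f$.
\item If $\theta:\R\to\R$ is Lipschitz and nondecreasing, then
\begin{equation}\label{eq:relabel}
u^Z[\theta\circ f]=\theta\circ u^Z[f].
\end{equation}
For coercive $f$, the set $\{u^Z[f](t,\cdot)\le0\}$ depends on $f$ only through $\{f\le 0\}$.
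\item If $f$ is convex, so is $u^Z[f](t,\cdot)$; see \cite{GGIS}.
\end{itemize}
We also introduce the drift control problem
\[
w^Z[f](t,x):=\inf_\alpha\E f\Big(x+\int_0^t\alpha_sds+B_t\Big),
\]
where $\alpha$ is progressively measurable with values in $Z$. It satisfies the dynamic programming principle. For $f\in C_b^\infty$ it is a bounded $C^{1,2}$ solution of
\begin{equation}\label{eq:hjb}
\partial_tw=\frac12\Delta w+\min_{b\in Z}b\cdot Dw,
\end{equation}
see \cite[Chapter IV]{FS}. When $Z=a\Bb$ we write $u^a$ and $w^a$. The sublevel sets of $u^a$ move with outward normal velocity $a-H/2$. By uniqueness, for $\gamma>0$,
\begin{equation}\label{eq:scale}
u^{\gamma a}\big[\gamma^{-1}f(\gamma\,\cdot)\big](t,x)=\gamma^{-1}u^a[f](\gamma^2t,\gamma x).
\end{equation}

\subsection{Lipschitz costs}

It costs nothing to allow more general choices than signs. At each step an independent copy of a random tuple $(\xi^1,\dots,\xi^L)$ is revealed. An \emph{online algorithm} selects one of its vectors, using the tuples revealed so far and independent randomness. Let $S_T$ be the sum of the first $T$ selected vectors.

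\begin{assum}\label{ass:main}
Each $\xi^j$ is a standard Gaussian vector in $\R^n$, and for some $a>0$,
\[
\E\max_{j\le L}\,p\cdot\xi^j=a|p|\qquad\mbox{for all }p\in\R^n.
\]
\end{assum}

\begin{rem}
The $\xi^j$ may be dependent. The signing problem is the tuple $(g,-g)$, for which $L=2$ and $a=\sqrt{2/\pi}$.
\end{rem}

Define $v_T[f](x):=\inf\E f(x+S_T)$, the infimum being over online algorithms. Let $\cP$ be the set of possible laws of the vector selected in one step. By backward induction the infimum is attained, $v_0=f$, and
\begin{equation}\label{eq:dp}
v_{k+1}(x)=\E\min_jv_k(x+\xi^j)=\min_{\nu\in\cP}\int v_k(x+\xi)\,\nu(d\xi).
\end{equation}
Put $\sigma:=\sqrt{1+\log L}$. Our first lemma says that any selection moves a Gaussian vector by a distance of order $\sigma$.

\begin{lem}\label{lem:coupling}
The set of means of the laws in $\cP$ is $a\Bb$, and $a\le\sqrt{2\log L}$. For every $\nu\in\cP$ there is a coupling of $\xi\sim\nu$ with $g$ such that
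\[
\E|\xi-g|^2\le2\log L,\qquad
\E\Big[(|\xi-g|+3a)^2e^{(|\xi-g|+3a)/\sigma}\Big]\le C_0\sigma^2,
\]
where $C_0\ge1$ is an absolute constant.
\end{lem}

\begin{proof}
Any mean $b$ satisfies $p\cdot b\le a|p|$ for all $p$, so $|b|\le a$. For a unit vector $e$, selecting a maximizer of $e\cdot\xi^j$ gives $e\cdot b=a$, hence $b=ae$. Mixtures of these rules give every point of $a\Bb$.

The selected vector is one of $L$ standard Gaussian vectors. Therefore $\nu$ has a density $\phi\le L$ with respect to the Gaussian law. Let $X$ be a Brownian motion under $\Pp$, let $P_t$ be the heat semigroup, and put $d\mathbb Q:=\phi(X_1)d\Pp$. Then $X_1\sim\nu$ under $\mathbb Q$. For $t<1$ set $\beta_t:=D\log P_{1-t}\phi(X_t)$. By Girsanov's theorem, $\tilde B_t:=X_t-\int_0^t\beta_sds$ is a $\mathbb Q$-Brownian motion. With $M_t:=\int_0^t\beta_s\cdot d\tilde B_s$, It\^o's formula gives
\begin{equation}\label{eq:foll}
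M_t+\tfrac12\langle M\rangle_t=\log P_{1-t}\phi(X_t)\le\log L.
\end{equation}
Hence
\[
\E^{\mathbb Q}e^{\langle M\rangle_t/8}\le\sqrt L\;\E^{\mathbb Q}e^{-M_t/2-\langle M\rangle_t/8}\le\sqrt L.
\]
In particular $M$ is a martingale, and \eqref{eq:foll} yields $\E^{\mathbb Q}\langle M\rangle_t\le2\log L$. Let $t\uparrow1$ and take $(\xi,g)=(X_1,\tilde B_1)$. As $|\xi-g|^2\le\langle M\rangle_1$, the first estimate follows. Applied to a law whose mean has length $a$, it gives $a\le\sqrt{2\log L}$.

Finally, let $N:=|\xi-g|/\sigma$. Jensen's inequality gives $\E e^{N^2/8}\le L^{1/(2\sigma^2)}\le e^{1/2}$. The second estimate follows from $3a/\sigma\le5$ and $(N+5)^2e^{N+5}\le Ce^{N^2/8}$.
\end{proof}

Let $s:=a+\sqrt{2\log L}$, and let $\cY$ be the class of random vectors $Y$ such that
\[
\E Y=0,\qquad\E|Y|^2\le s^2,\qquad\E\big[|Y|^2e^{|Y|/\sigma}\big]\le C_0\sigma^2.
\]
We compare $v$ with $w$, and then $w$ with $u$. In both comparisons a function $\psi$ penalizes the distance between the two states, and the stronger controller has a spare drift $\delta$ with which to reduce it.

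\begin{lem}\label{lem:discrete}
Let $0\le\delta\le a$. Let $\psi\ge0$ be continuous, and suppose that for each integer $k\ge0$ and each $z$ there is $\omega\in\delta\Bb$ with
\begin{equation}\label{eq:P1}
\E\psi(k,z+\omega+Y)\le\psi(k+1,z)\qquad\mbox{for all }Y\in\cY.
\end{equation}
Let $f,h$ be Lipschitz functions such that
\begin{equation}\label{eq:data}
f(x)\le h(y)+\psi(0,x-y)\qquad\mbox{for all }x,y.
\end{equation}
Then, for all $k,x,y$,
\begin{align*}
v_k[f](x)&\le w^{a-\delta}[h](k,y)+\psi(k,x-y),\\
w^{a+\delta}[f](k,x)&\le v_k[h](y)+\psi(k,x-y).
\end{align*}
\end{lem}

\begin{proof}
We use induction on $k$. Fix $x,y$, and take $\omega$ from \eqref{eq:P1} with $z=x-y$.

For the first inequality, let $\alpha$ be a control with $|\alpha|\le a-\delta$, and put $I:=\int_0^1\alpha_tdt$. By Lemma \ref{lem:coupling} some $\nu\in\cP$ has mean $\E I+\omega$. On an enlarged probability space, couple $\xi\sim\nu$ with $B_1$ as in that lemma. The vector
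\[
Y:=\xi-(B_1+I)-\omega=(\xi-B_1-\E\xi)-(I-\E I)
\]
is centered, has $L^2$ norm at most $s$, and satisfies $|Y|\le|\xi-B_1|+3a$. So $Y\in\cY$. By \eqref{eq:dp} and the induction hypothesis,
\[
v_{k+1}[f](x)\le\E v_k[f](x+\xi)\le\E w^{a-\delta}[h](k,y+B_1+I)+\E\psi(k,z+\omega+Y).
\]
Apply \eqref{eq:P1} and take the infimum over $\alpha$.

For the second inequality, let $\nu\in\cP$ and couple $\xi\sim\nu$ with $B_1$ in the same way. Use the constant control $\alpha:=\E\xi+\omega$, of length at most $a+\delta$. Then $Y:=B_1+\E\xi-\xi\in\cY$, and
\begin{align*}
w^{a+\delta}[f](k+1,x)&\le\E w^{a+\delta}[f](k,x+\alpha+B_1)\\
&\le\E v_k[h](y+\xi)+\E\psi(k,z+\omega+Y).
\end{align*}
Apply \eqref{eq:P1} and minimize over $\nu$.
\end{proof}

The next lemma involves the largest eigenvalue of $D^2\psi$ rather than its trace. This is why the dimension does not appear in our estimates.

\begin{lem}\label{lem:pde}
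Let $\delta\ge0$ and $Z':=Z+\delta\Bb$. Let $\psi\ge0$ be of class $C^{1,2}$, tend to infinity as $|z|\to\infty$ locally uniformly in $t\ge 0$, and satisfy
\begin{equation}\label{eq:P2}
\partial_t\psi\ge\tfrac12\lambda_{\max}(D^2\psi)-\delta|D\psi|.
\end{equation}
If the Lipschitz functions $f,h$ satisfy \eqref{eq:data}, then
\begin{align*}
u^{Z'}[f](t,x)&\le w^Z[h](t,x)+\psi(t,0),\\
w^{Z'}[f](t,x)&\le u^Z[h](t,x)+\psi(t,0).
\end{align*}
In particular, for every $1$-Lipschitz $f$,
\begin{equation}\label{eq:uw}
|u^Z[f](t,x)-w^Z[f](t,x)|\le\sqrt t.
\end{equation}
\end{lem}

\begin{proof}
Condition \eqref{eq:data} is preserved if $f$ and $h$ are truncated at the same levels, or convolved with the same mollifier. Truncation can be removed in the limit, by \eqref{eq:relabel} for $u$ and by the boundedness of the controls for $w$. Mollification can be removed because both solution maps are nonexpansive in the uniform norm. We may thus assume that $f,h\in C_b^\infty$.

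Write $u=u^{Z'}[f]$ and $w=w^Z[h]$, and suppose that the first inequality fails at some time smaller than $T$. Put
\[
W(t,y):=w(t,y)+\frac\eta{T-t}+\eta'\sqrt{1+|y|^2}.
\]
Choose $\eta>0$ small, and then $\eta'>0$ small. By \eqref{eq:hjb},
\begin{equation}\label{eq:strict}
\partial_tW-\tfrac12\Delta W-\min_{b\in Z}b\cdot DW
\ge\frac\eta{T^2}-\eta'\Big(\frac n2+\max_{b\in Z'}|b|\Big)>0.
\end{equation}
Moreover, $u(t,x)-W(t,y)-\psi(t,x-y)$ attains a positive maximum over $[0,T)\times\R^{2n}$ at some $(t_0,x_0,y_0)$. By \eqref{eq:data}, $t_0>0$. Let $z_0:=x_0-y_0$. Below, $W$ and its derivatives are evaluated at $(t_0,y_0)$, and those of $\psi$ at $(t_0,z_0)$. Maximality in $y$ gives
\[
DW=D\psi=:p,\qquad-D^2W\le D^2\psi.
\]
Up to an additive constant, $(t,x)\mapsto W(t,x-z_0)+\psi(t,z_0)$ touches $u$ from above at $(t_0,x_0)$. By \eqref{eq:visc},
\[
\partial_tW+\partial_t\psi\le\tfrac12\Delta W+\tfrac12\lambda_{\max}(D^2\psi)+\min_{b\in Z}b\cdot p-\delta|p|.
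\]
Together with \eqref{eq:P2}, this contradicts \eqref{eq:strict}.

For the second inequality, write $u=u^Z[h]$ and
\[
W(t,x):=w^{Z'}[f](t,x)-\frac\eta{T-t}-\eta'\sqrt{1+|x|^2}.
\]
Now $\partial_tW<\frac12\Delta W+\min_{b\in Z'}b\cdot DW$. If the inequality fails, then $W(t,x)-u(t,y)-\psi(t,x-y)$ has a positive maximum with $t_0>0$. There $DW=D\psi=:p$ and $D^2W\le D^2\psi$. Up to a constant, $(t,y)\mapsto W(t,y+z_0)-\psi(t,z_0)$ touches $u$ from below. Hence
\begin{align*}
\partial_tW&\ge\partial_t\psi+\tfrac12\Delta W-\tfrac12\lambda_{\max}(D^2\psi)+\min_{b\in Z}b\cdot p\\
&\ge\tfrac12\Delta W+\min_{b\in Z'}b\cdot p,
\end{align*}
which is again a contradiction.

To obtain \eqref{eq:uw}, take $\delta=0$, $h=f$ and $\psi=\sqrt{|z|^2+t+\e}$. We have $\partial_t\psi=1/(2\psi)$ and $\lambda_{\max}(D^2\psi)\le1/\psi$. Let $\e\downarrow0$.
\end{proof}

When $\delta>0$ there is a penalty that stays bounded in time. It is an exponential Lyapunov function of the kind used by Hajek \cite{H}.

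\begin{lem}\label{lem:penalty}
For $0<\delta\le a$, put $\kappa:=4C_0\sigma^2/\delta$, $\lambda:=\delta/(4\kappa)$, and
\[
\Phi(z):=\exp\sqrt{1+|z|^2/\kappa^2},\qquad
\psi_\delta(t,z):=e^{-\lambda t}\Phi(z)+30(1-e^{-\lambda t}).
\]
Every positive multiple of $\psi_\delta$ satisfies \eqref{eq:P1} and \eqref{eq:P2}. Moreover,
\[
\psi_\delta(t,0)\le30,\qquad\psi_\delta(0,z)\ge e^{|z|/\kappa}\ge|z|/\kappa.
\]
\end{lem}

\begin{proof}
Since $\delta\le\sqrt2\,\sigma$, we have $\kappa\ge\max(\sigma,\delta)$. Also $\kappa^{-2}\le C_0\sigma^2\kappa^{-2}=\lambda\le1/4$. Differentiation gives
\begin{gather*}
|D\log\Phi|\le\frac1\kappa,\qquad\lambda_{\max}(D^2\Phi)\le\frac{2\Phi}{\kappa^2},\\
\frac z{|z|}\cdot D\log\Phi(z)\ge\frac1{2\kappa}\quad\mbox{if }|z|\ge\kappa,
\end{gather*}
and $\Phi(z)\le10$ if $|z|<2\kappa$. By Taylor's formula, for $Y\in\cY$,
\[
\E\Phi(z+Y)\le\Phi(z)\Big(1+\kappa^{-2}\E\big[|Y|^2e^{|Y|/\kappa}\big]\Big)\le e^\lambda\Phi(z).
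\]
If $|z|\ge2\kappa$, take $\omega=-\delta z/|z|$, so that $\Phi(z+\omega)\le e^{-2\lambda}\Phi(z)$. If $|z|<2\kappa$, take $\omega=0$ and note that $10(e^\lambda-e^{-\lambda})\le30(1-e^{-\lambda})$. In both cases
\[
\E\Phi(z+\omega+Y)\le e^{-\lambda}\Phi(z)+30(1-e^{-\lambda}),
\]
which implies \eqref{eq:P1}. Next,
\[
\tfrac12\lambda_{\max}(D^2\Phi)-\delta|D\Phi|
\le\lambda\Phi-2\lambda\Phi\,\mathbf 1_{\{|z|\ge2\kappa\}}\le\lambda(30-\Phi).
\]
Multiplying by $e^{-\lambda t}$ gives \eqref{eq:P2}. The remaining bounds are immediate.
\end{proof}

We can now state the main result.

\begin{thm}\label{thm:main}
Suppose Assumption \ref{ass:main} holds. Let $f$ be $1$-Lipschitz, $x\in\R^n$ and $T\in\mathbb N$. Write $U(b):=u^b[f](T,x)$.
\begin{enumerate}
\item[(i)] We have $|v_T[f](x)-U(a)|\le\big(1+a+\sqrt{2\log L}\big)\sqrt T$.
\item[(ii)] For $0<\delta\le a$,
\[
U(a+\delta)-\frac{C\sigma^2}\delta\le v_T[f](x)\le U(a-\delta)+\frac{C\sigma^2}\delta.
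\]
\item[(iii)] For $0<\delta\le a$ and $\rho>0$, some online algorithm satisfies
\[
\Pp\big[f(x+S_T)\ge U(a-\delta)+\rho\big]\le60\,e^{-c\delta\rho/\sigma^2},
\]
and every online algorithm satisfies
\[
\Pp\big[f(x+S_T)\le U(a+\delta)-\rho\big]\le60\,e^{-c\delta\rho/\sigma^2}.
\]
\end{enumerate}
\end{thm}

\begin{proof}
(i) By Jensen's inequality, $\psi(k,z)=\sqrt{|z|^2+s^2k}$ satisfies \eqref{eq:P1} with $\delta=0$. Lemma \ref{lem:discrete} with $h=f$ gives $|v_T[f](x)-w^a[f](T,x)|\le s\sqrt T$. Add \eqref{eq:uw}.

\medskip\noindent
For the other two parts, let $\psi:=\psi_{\delta/2}$, whose parameter is $\kappa=8C_0\sigma^2/\delta$. Let $\gamma>0$, and let $f_0,f_1,f_2$ be Lipschitz functions with
\begin{equation}\label{eq:chain}
f_{j+1}(y)\le f_j(y')+\gamma\psi(0,y-y')\qquad\mbox{for all }y,y'\mbox{ and }j=0,1.
\end{equation}
Apply Lemmas \ref{lem:discrete} and \ref{lem:pde}, each with spare drift $\delta/2$. At $(T,x)$ we obtain
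\begin{align}
v_T[f_2]&\le w^{a-\delta/2}[f_1]+30\gamma\le u^{a-\delta}[f_0]+60\gamma,\label{eq:up}\\
u^{a+\delta}[f_2]&\le w^{a+\delta/2}[f_1]+30\gamma\le v_T[f_0]+60\gamma.\label{eq:down}
\end{align}

\noindent(ii) Take $f_0=f_1=f_2=f$ and $\gamma=\kappa$.

\medskip\noindent(iii) Let $\theta(y):=\min(1,\max(0,y))$. For a level $\ell\in\R$ put
\[
f_j:=\theta\Big(\frac{3(f-\ell)}\rho-j\Big),\qquad\gamma:=e^{-\rho/(3\kappa)}.
\]
If $|y-y'|\le\rho/3$, then $f_{j+1}(y)\le f_j(y')$. Otherwise $\gamma\psi(0,y-y')\ge1$. So \eqref{eq:chain} holds.

Take first $\ell=U(a-\delta)$. By \eqref{eq:relabel}, $u^{a-\delta}[f_0](T,x)=0$, and \eqref{eq:up} gives $v_T[f_2](x)\le60\gamma$. Since $f_2=1$ on $\{f\ge\ell+\rho\}$, an optimal algorithm for $f_2$ satisfies the first bound.

Take next $\ell=U(a+\delta)-\rho$. By \eqref{eq:relabel}, $u^{a+\delta}[f_2](T,x)=1$. By \eqref{eq:down}, every algorithm has $\E f_0(x+S_T)\ge1-60\gamma$. Since $f_0\le1$, and $f_0=0$ on $\{f\le\ell\}$, the second bound follows.
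\end{proof}

\begin{rem}
For signs, $1+\sqrt{2/\pi}+\sqrt{2\log2}<3$, which proves \eqref{eq:intro}. The order $\sqrt T$ cannot be improved. For $n=1$ and $f(x)=(x+aT)^+$ we have $u^a[f](T,0)=0$, whereas $v_T[f](0)=\E(aT-\sum_{k\le T}|g_k|)^+$ has order $\sqrt T$ by the central limit theorem.
\end{rem}

\subsection{Target sets and norms}

From now on we consider signs, so that $a=\sqrt{2/\pi}$. For a nonempty closed set $A$, let $A(\rho):=\{\dist(\cdot,A)\le\rho\}$, and define the flow of $A$ with forcing $b$ by
\[
\mathcal M^b_t(A):=\big\{u^b[\dist(\cdot,A)](t,\cdot)\le0\big\}.
\]

\begin{cor}\label{cor:sets}
Let $0<\delta\le a$ and $\rho>0$.
\begin{itemize}
\item If $0\in\mathcal M^{a-\delta}_T(A)$, then some online algorithm satisfies $\Pp[S_T\in A(\rho)]\ge1-60e^{-c\delta\rho}$.
\item If $0\notin\mathcal M^{a+\delta}_T(A(\rho))$, then every online algorithm satisfies $\Pp[S_T\in A]\le60e^{-c\delta\rho}$.
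\end{itemize}
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:main}(iii) to $f=\dist(\cdot,A)$ and $x=0$. The first hypothesis says that $U(a-\delta)=0$. As $\dist(\cdot,A(\rho))=(f-\rho)^+$, the second says that $U(a+\delta)>\rho$, by \eqref{eq:relabel}.
\end{proof}

\begin{rem}
The enlargement $\rho$ needed for a given probability depends on neither $n$, $T$ nor $A$. For a perceptron target $A=(\sqrt TE)^n$, with $E\subset\R$ an arbitrary closed set, any choice $1\ll\rho\ll\sqrt T$ makes the failure probabilities vanish while enlarging $E$ by only $o(1)$.
\end{rem}

Let $\|\cdot\|$ be a norm on $\R^n$, with unit ball $K$ and dual ball $K^\circ$. Let $r$ be the largest number with $r\Bb\subset K$, and let $k_*:=(r\,\E\|g\|)^2$ be the Dvoretzky dimension. We compare the online discrepancy $D_T$ with a geometric quantity $R_T$ and a penalized Gaussian width $G_T$:
\begin{align*}
D_T&:=\inf_{\rm online}\E\|S_T\|,\\
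R_T&:=\inf\big\{R>0:\mathcal M^a_T(RK)\ne\emptyset\big\},\\
G_T&:=\sup_V\E\Big[V\cdot B_T-a\int_0^T\big|\E[V|\mathcal F_t]\big|\,dt\Big].
\end{align*}
The supremum is over $\mathcal F_T$-measurable vectors $V$ with values in $K^\circ$.

\begin{thm}\label{thm:norm}
For every norm and every integer $T\ge1$,
\[
\Big|\frac{R_T}{D_T}-1\Big|+\Big|\frac{G_T}{D_T}-1\Big|\le\frac C{\sqrt{rD_T}},
\qquad rD_T\ge\frac{\sqrt{k_*}}5.
\]
Moreover, let $0<\e\le1$. Some online algorithm has $\|S_T\|\le(1+\e)R_T$, and every online algorithm has $\|S_T\|\ge(1-\e)R_T$, in each case with probability at least $1-60e^{-c\e^2rR_T}$.
\end{thm}

\begin{proof}
Let $f=\|\cdot\|$, which is $(1/r)$-Lipschitz. The function $u^a[f](t,\cdot)$ is even and convex, so
\[
R_t=\min_xu^a[f](t,x)=u^a[f](t,0).
\]
By comparison with constants, $R_t$ is nondecreasing in $t$. By \eqref{eq:scale}, $u^{\gamma a}[f](T,0)=R_{\gamma^2T}/\gamma$. Thus, for $0<\e\le1/2$,
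\begin{equation}\label{eq:stab}
u^{(1+\e)a}[f](T,0)\ge\frac{R_T}{1+\e},\qquad
u^{(1-\e)a}[f](T,0)\le\frac{R_T}{1-\e}.
\end{equation}
The probability bounds are empty if $R_T=0$. Otherwise they follow from \eqref{eq:stab} and Theorem \ref{thm:main}(iii), applied to $rf$ with $\delta=\e a/3$ and $\rho=\e rR_T/2$.

Next we identify $G_T$. We have
\[
w^a[f](T,0)=\inf_\alpha\sup_V\E\Big[V\cdot B_T+\int_0^T\E[V|\mathcal F_t]\cdot\alpha_t\,dt\Big].
\]
Both $\alpha$ and $V$ range over convex, weakly compact subsets of $L^2$ spaces, and the functional is affine and continuous in each. By the minimax theorem we may minimize over $\alpha$ first, which gives $w^a[f](T,0)=G_T$.

By Theorem \ref{thm:main}(ii) and \eqref{eq:stab}, $D_T$ lies in the interval
\[
\Big[\frac{R_T}{1+\e}-\frac C{\e r},\ \frac{R_T}{1-\e}+\frac C{\e r}\Big].
\]
So does $G_T$, by Lemmas \ref{lem:pde} and \ref{lem:penalty}, and so does $R_T$. In particular $R_T\le2D_T+C/(\e r)$. The three numbers therefore differ by at most
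\begin{equation}\label{eq:three}
C\Big(\e D_T+\frac1{\e r}\Big).
\end{equation}

It remains to bound $D_T$ from below. Conditioning on $S_{T-1}$ gives $D_T\ge\inf_x\E\min_\pm\|x\pm g\|$. The average of the two norms is at least $\|g\|$. Half their difference is a centered $(1/r)$-Lipschitz function of $g$, so its variance is at most $r^{-2}$. Hence $rD_T\ge\sqrt{k_*}-1$. There is also a unit vector $e$ with $r\|y\|\ge|e\cdot y|$ for all $y$. As $|e\cdot g|$ has density at most $a$,
\[
rD_T\ge\inf_{y\in\R}\E\big|y-|e\cdot g|\big|\ge\frac1{4a}>\frac14.
\]
The two bounds together give $rD_T\ge\sqrt{k_*}/5$. Now take $\e=\frac14(rD_T)^{-1/2}\le\frac12$ in \eqref{eq:three}.
\end{proof}

\begin{rem}
The relative error is $O(k_*^{-1/4})$, uniformly in $T$. If $K$ is in John's position, then $k_*\ge c\log n$ \cite{MS}. So $D_T\sim R_T\sim G_T$ as $n\to\infty$, uniformly over all norms in this position and all horizons.
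\end{rem}

\begin{rem}
The lower bounds hold for all online algorithms, whatever their running time. The algorithms in the upper bounds come from dynamic programming, and we make no claim about their efficiency.
\end{rem}

\section{Some extensions}\label{sec:3}

\subsection{Signing in batches}

Suppose that the vectors are revealed $m$ at a time, and that the $m$ signs of a batch are chosen together. For $T$ a multiple of $m$, let $v^{(m)}_T[f]$ and $D_T^{(m)}$ be the resulting value and discrepancy. The next result bounds the worth of this extra information.

\begin{prop}
For every $1$-Lipschitz $f$,
\[
\big|v_T^{(m)}[f](x)-u^a[f](T,x)\big|\le3\sqrt{mT}.
\]
Moreover, $D_T^{(m)}/R_T\to1$ along any sequence of norms, horizons and batch sizes with $m=o(rR_T)$.
\end{prop}

\begin{proof}
The $L=2^m$ vectors $m^{-1/2}\sum_{i\le m}\e_ig_i$, $\e\in\{\pm1\}^m$, satisfy Assumption \ref{ass:main} with $\sqrt m\,a$ in place of $a$. Apply Theorem \ref{thm:main} with $T/m$ steps, cost $m^{-1/2}f(\sqrt m\,\cdot)$ and initial point $x/\sqrt m$. Multiply by $\sqrt m$ and use \eqref{eq:scale}. The error in (i) is at most $\sqrt m\cdot3\sqrt m\cdot\sqrt{T/m}$. In (ii), with spare drift $\sqrt m\,\delta$, it is at most $Cm/\delta$, because $\sigma^2\le2m$. By \eqref{eq:stab}, for $0<\e\le1/2$,
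\[
\frac{R_T}{1+\e}-\frac{Cm}{\e r}\le D_T^{(m)}\le\frac{R_T}{1-\e}+\frac{Cm}{\e r}.\qedhere
\]
\end{proof}

\subsection{The non-Gaussian case}

We return to one sign at a time, and let the vectors be independent with law $\mu$. Denote the value by $v_T^\mu[f]$.

\begin{assum}\label{ass:ng}
The law $\mu$ is symmetric with identity covariance. Either it satisfies a Poincar\'e inequality with constant $\Lambda$, or its coordinates are independent with fourth moments at most $\Lambda$.
\end{assum}

For $\xi\sim\mu$, the possible means of the signed vector form the zonoid
\[
Z_\mu:=\big\{\E[\theta(\xi)\xi]:|\theta|\le1\big\}\subset\Bb,
\qquad\min_{b\in Z_\mu}b\cdot p=-\E|p\cdot\xi|.
\]
The forcing now depends on the normal direction. Below, $C_\Lambda$ denotes a constant depending only on $\Lambda$, and $W_2$ is the quadratic Wasserstein distance.

\begin{lem}\label{lem:w2}
Under Assumption \ref{ass:ng}, for every probability measure $\nu\le2\mu$ and every integer $\ell\ge1$,
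\[
W_2^2(\nu,\mu)\le C_\Lambda\sqrt n,\qquad
W_2^2\big(\mu^{*\ell},N(0,\ell I)\big)\le C_\Lambda n.
\]
\end{lem}

\begin{proof}
Let $\phi=d\nu/d\mu$, so that $|\phi-1|\le1$. In the Poincar\'e case, the inequality $W_2(\nu,\mu)\le2\|\nu-\mu\|_{\dot H^{-1}(\mu)}$ of \cite{P} gives $W_2(\nu,\mu)\le2\sqrt\Lambda$. The second bound, with right-hand side $(\Lambda-1)n$, is the central limit theorem of Courtade, Fathi \& Pananjady \cite{CFP}.

In the product case, Rio \cite{R} proved the second bound for $n=1$ with right-hand side $C\Lambda$, and we sum over the coordinates. For the first bound we couple the coordinates successively, as in \cite{JL}. At stage $i$, couple optimally the conditional law of the $i$-th coordinate under $\nu$ with the $i$-th marginal of $\mu$. Recall that $W_2^2(\pi,\pi')\le2\int y^2\,|\pi-\pi'|(dy)$ on the line \cite[Theorem 6.15]{V}. Put $\phi_i:=\E_\mu[\phi|\xi_1,\dots,\xi_i]$. By the Cauchy--Schwarz inequality and the orthogonality of martingale increments,
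\[
W_2^2(\nu,\mu)\le2\sum_{i=1}^n\E_\mu\big[\xi_i^2|\phi_i-\phi_{i-1}|\big]
\le2\sqrt{\Lambda n}\,\|\phi-1\|_{L^2(\mu)}.\qedhere
\]
\end{proof}

\begin{thm}\label{thm:ng}
Suppose Assumption \ref{ass:ng} holds. For every $1$-Lipschitz $f$ and every integer $T\ge\sqrt n$,
\[
\big|v^\mu_T[f](x)-u^{Z_\mu}[f](T,x)\big|\le C_\Lambda n^{1/4}\sqrt T.
\]
\end{thm}

\begin{proof}
We use the following form of the induction in Lemma \ref{lem:discrete}. Consider two control problems with terminal cost $f$ and $J$ stages, in which the admissible laws of the increments do not depend on the state. Suppose that at each stage any increment of either problem can be coupled with an increment of the other, with a centered difference of second moment at most $\tau^2$. Then the penalty $\sqrt{|z|^2+\tau^2k}$ shows that the values differ by at most $\tau\sqrt J$.

Let $\tilde v_T$ be the value of the problem whose increments are $b+\xi$, where $b\in Z_\mu$ is chosen before $\xi\sim\mu$ is drawn. By symmetry of $\mu$, a signed vector has a law $\nu\le2\mu$, and the means of these laws are exactly the points of $Z_\mu$. Match the means and use the first bound of Lemma \ref{lem:w2}. This gives $|v^\mu_T-\tilde v_T|\le C_\Lambda n^{1/4}\sqrt T$.

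Now split the horizon into $J\le2T/\sqrt n$ blocks of lengths $\ell\le\lceil\sqrt n\,\rceil$, and regard each block as one stage. An increment for $\tilde v$ is the sum of a noise with law $\mu^{*\ell}$ and a random drift in $\ell Z_\mu$. An increment for $w^{Z_\mu}$ is the sum of $B_\ell$ and a random drift in $\ell Z_\mu$. Given a control in either problem, use in the other the constant control with the same mean drift. Couple the two noises by the second bound of Lemma \ref{lem:w2}. The difference is centered, with $L^2$ norm at most $C_\Lambda\sqrt n+\ell$. Hence
\[
|\tilde v_T-w^{Z_\mu}[f](T,\cdot)|\le C_\Lambda\sqrt{nJ}\le C_\Lambda n^{1/4}\sqrt T.
\]
We conclude by \eqref{eq:uw}.
\end{proof}

\begin{rem}
The error is $o(T)$ when $T\gg\sqrt n$. The zonoid cannot in general be replaced by a ball: for $f(x)=x_1$, the value at the origin is $-T$ with Rademacher coordinates and $-aT$ with Gaussian ones. On the other hand, the error is too large to recover the universality theorem of \cite{JL} for the maximum norm.
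\end{rem}

\section{Examples}\label{sec:4}

\subsection{Three norms}

\subsubsection*{The Euclidean norm}

For $n\ge2$ a ball remains a ball, and its radius solves $\dot\varrho=a-(n-1)/(2\varrho)$. Integrating up to extinction, we find
\[
R_T=\sqrt{\frac\pi8}\,(n-1)\,y,\qquad\mbox{where }y\in(0,1)\mbox{ solves}\quad
-y-\log(1-y)=\frac{4T}{\pi(n-1)}.
\]
Theorem \ref{thm:norm} gives $|D_T-R_T|\le C\sqrt{D_T}$ for all $n\ge2$ and $T\ge1$. The greedy rule for this norm was analyzed through an ordinary differential equation in \cite{KL}.

\subsubsection*{The maximum norm}

If $T/n\to\theta\in(0,\infty)$, then by \cite{FJLN} (see also \cite{JL}) the ratio $D_T/\sqrt n$ converges to
\[
\inf\Big\{\Big\|\beta_\theta+\int_0^\theta\alpha_tdt\Big\|_{L^\infty}:\ \E\alpha_t^2\le\frac2\pi\mbox{ for a.e. }t\Big\},
\]
where $\beta$ is a scalar Brownian motion and $\alpha$ is progressively measurable. By Theorem \ref{thm:norm} this number is also the limit of $R_T/\sqrt n$, where $R_T$ is the half-width of the smallest cube that survives the forced flow until time $T$. Since $k_*\sim2\log n$, the equivalence $D_T\sim R_T$ holds at all other horizons too.

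\subsubsection*{The operator norm}

Equip the symmetric $d\times d$ matrices with the Frobenius inner product. The standard Gaussian vector is then a GOE matrix, as in \cite{KZ}. For the operator norm we have $r=1$ and $k_*\sim2d$. Hence each of $R_T$ and $G_T$ gives the optimal online matrix discrepancy up to a factor $1+O(d^{-1/4})$, whatever the number of matrices.

\subsection{Extinction of convex bodies}

Without forcing, the control problem is a Gaussian integral, and the comparison gives information about the flow. Let $K$ be a convex body, not necessarily symmetric, moving by the usual mean curvature flow with inward velocity $H$. For $z$ in its interior, let $\tau_K(z)$ be the last time at which the evolving body contains $z$, and let $\|\cdot\|_{K-z}$ be the gauge of $K-z$.

\begin{prop}
In every dimension $n\ge2$,
\[
\Big|\frac1{\sqrt{2\tau_K(z)}}-\E\|g\|_{K-z}\Big|\le\frac1{\dist(z,\partial K)}.
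\]
In particular, the extinction time of an origin-symmetric convex body with $k_*\ge4$ is
\[
\frac{1+O(k_*^{-1/2})}{2\,(\E\|g\|_K)^2},
\]
with an absolute implied constant.
\end{prop}

\begin{proof}
The function $f=\|\cdot\|_{K-z}$ has Lipschitz constant $1/\dist(z,\partial K)$. By \eqref{eq:scale}, $u^0[f](t,0)=\sqrt t\,u^0[f](1,0)$. Equation \eqref{eq:mcf} runs at half the usual speed, so the body contains $z$ at time $t$ if and only if $u^0[f](2t,0)\le1$. Thus $u^0[f](1,0)=(2\tau_K(z))^{-1/2}$. As $w^0[f](1,0)=\E f(g)$, the first claim is \eqref{eq:uw}. A symmetric convex body stays symmetric and convex, so its extinction time is $\tau_K(0)$.
\end{proof}

For instance, the unit ball of $\ell_1^n$ disappears at time $\frac\pi{4n^2}\big(1+O(n^{-1/2})\big)$. The unit ball of the operator norm on symmetric $d\times d$ matrices disappears at time $(1+o(1))/(4d)$.

\end{document}
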